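\documentclass[a4paper,10pt,leqno,twoside]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tPi}{\widetilde{\Pi}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\alphlist}{\begin{list}{(\alph{enumi})}{\usecounter{enumi}}}
\newcommand{\listend}{\end{list}}

\newtheorem{definition}{Definition}[section]
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{question}[definition]{Question}
\newtheorem{bem}[definition]{Remark}

\numberwithin{equation}{section}

\title{\Large\textsc{A minimal and mixing analytic diffeomorphism\\ of the two-torus}}
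\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A minimal irrational pseudo-rotation with bounded mean motion is an extension of
a rotation, and so it is never mixing. We show that mixing does occur when the
mean motion is unbounded. More precisely, we construct a real-analytic
area-preserving diffeomorphism of the two-torus which is minimal, uniquely
ergodic and mixing. It can be taken arbitrarily close to any rotation, with an
arbitrarily Liouvillean rotation vector. Analytic examples of this kind were
known on the three-torus, whereas analytic pseudo-rotations of the disc and the
sphere are known not to be mixing.
\end{abstract}

\section{Introduction}
\label{Intro}

Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ homotopic to the identity, with
lift $F$. Its rotation set consists of all limits of sequences
$(F^{n_i}(z_i)-z_i)/n_i$ with $n_i\to\infty$ \cite{MZ}. If this set is a single
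vector $\rho=(\rho_1,\rho_2)$ and $1,\rho_1,\rho_2$ are rationally independent,
then $f$ is called an {\em irrational pseudo-rotation}. It has {\em bounded mean
motion} if the deviations
\begin{equation}
  D(n,z) \ := \ F^n(z)-z-n\rho
\end{equation}
are bounded independently of $n$ and $z$. This property keeps the dynamics close
to those of the rotation $R_\rho$.

\begin{thm}[\cite{J1}] \label{t.jaeger}
  A minimal irrational pseudo-rotation with bounded mean motion is
  semi-conjugate to the corresponding irrational rotation.
\end{thm}

On the other side of the dichotomy, J\"ager showed in \cite{J2} that unbounded
mean motion forces a non-wandering irrational pseudo-rotation to have sensitive
dependence on initial conditions. We are concerned with a much stronger form of
instability, which is not considered there: {\em can a smooth area-preserving
diffeomorphism of $\T^2$ be both minimal and mixing?}

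The known constructions stop short of this. Analytic time changes of irrational
flows on $\T^2$ can be weakly mixing \cite{Sh}, but Kochergin proved that smooth
ones are never mixing \cite{K72}. He obtained mixing flows on $\T^2$ by allowing
fixed points \cite{K75}, and mixing special flows over rotations by allowing
roof functions that are not Lipschitz \cite{K02}. Fayad constructed minimal
mixing analytic flows, and hence diffeomorphisms, on $\T^3$ \cite{F}. His argument
needs two frequencies in the base of a special flow, and so it needs three
dimensions. The method of approximation by conjugation \cite{AK,FK} applies to
$\T^2$, but in its usual form it produces {\em rigid} maps, meaning that some
sequence of iterates $f^{n_i}$, $n_i\to\infty$, converges uniformly to the
identity. Finally, Avila announced a minimal ${\cal C}^\infty$-diffeomorphism of
$\T^2$ whose rotation set is a non-trivial segment (see \cite{KPS}). By a theorem
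of Kocsard \cite{Ko} such a map is {\em topologically} mixing, but it is neither
a pseudo-rotation nor uniquely ergodic.

There are also obstructions. Avila, Fayad, Le Calvez, Xu and Zhang proved that
analytic area-preserving pseudo-rotations of the disc and the sphere are never
topologically mixing, and that smooth ones with non-Brjuno rotation number are
rigid \cite{AFLXZ}. Wang and Zhang proved rigidity for area-preserving Lipschitz
irrational pseudo-rotations of $\T^2$ which have bounded mean motion and satisfy
\begin{equation} \label{e.superliouville}
  \liminf_{n\to\infty}\ \frac1n \log \dist(n\rho,\Z^2) \ = \ -\infty
\end{equation}
\cite[Theorem 1]{WZ}; see also \cite{CWZ} for recent work on rigidity beyond
bounded mean motion. We know of no published minimal mixing diffeomorphism of
$\T^2$, even of class ${\cal C}^\infty$. Our result provides an analytic one.

\begin{thm} \label{t.main}
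  There exists a real-analytic area-preserving diffeomorphism $f$ of $\T^2$,
  homotopic to the identity, which is minimal, uniquely ergodic and mixing with
  respect to Lebesgue measure. Moreover, given $\alpha\in\R^2$, $r,\gamma>0$ and a
  function $\psi:\N\to(0,\infty)$, it can be chosen with the following properties.
  \alphlist
  \item A lift $F$ of $f$ extends holomorphically to the strip
    $|\mathrm{Im}\,z_1|,|\mathrm{Im}\,z_2|<r$, and $\|F(z)-z-\alpha\|<\gamma$ on
    this strip.
  \item $f$ is an irrational pseudo-rotation, and its rotation vector satisfies
    $\dist(n\rho,\Z^2)<\psi(n)$ for infinitely many $n$.
  \listend
\end{thm}

A mixing map is not rigid, and by Theorem~\ref{t.jaeger} our examples have
unbounded mean motion. Taking $\psi(n)=e^{-n^2}$, we see that the rigidity theorem
of Wang and Zhang is false without its hypothesis on the deviations.

\begin{cor}
  There exists an analytic area-preserving irrational pseudo-rotation of $\T^2$
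  which satisfies (\ref{e.superliouville}) and is not rigid.
\end{cor}

Our approach has parallels with two ideas in \cite[Section 3]{J2}. One is that a small set is torn
apart when its points have very different deviations. The other is that large
deviations can be produced by conjugating with vertical and horizontal shears in
turn. In that construction each approximating map is periodic, so that the
deviations cancel at the end of each period. We also alternate directions, but we
approximate by integrable twist maps. A vertical twist is perturbed by a slow
horizontal drift, together with a small time change which prevents the
cancellation. The result is conjugate to a horizontal twist, so the step can be
repeated (Section~\ref{Twists}). The main estimate shows that short segments are
stretched at {\em all} large times, uniformly in the size of the drift
(Section~\ref{Deviations}). The conjugacies are given by entire maps without
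critical points on the relevant complex domains. They need not be injective
there, and this is what allows us to pass to an analytic limit
(Section~\ref{Construction}).

Deducing mixing from the stretching of segments under a time change goes back to
Kochergin \cite{K75}. Letting two mechanisms of stretching relieve each other on
overlapping ranges of times is the principle of Fayad's construction \cite{F},
which builds on an example of Yoccoz. We have not seen the details of Avila's
unpublished construction, and it may share features with ours.
\medskip

\noindent{\bf Notation and terminology.} Maps of $\T^2$ that are given by
formulas are identified with the lifts defined by the same formulas. We write
$R_\alpha(z)=z+\alpha$ and $\iota(x,y)=(y,x)$. A {\em vertical circle} is a set
$\{x\}\times\T^1$. The closed strip $\{|\mathrm{Im}\,z_1|,|\mathrm{Im}\,z_2|\leq
r\}$ in $\C^2/\Z^2$ is denoted by $S_r$, and $\|\cdot\|_r$ is the supremum norm on
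$S_r$. Invariant measures are always probability measures.

\section{Twists and their perturbations}
\label{Twists}

This section describes a single step of the construction. For $p\in\N$ and
$\eps>0$, let
\begin{equation}
  \Pi_{p,\eps}(x) \ := \ c_\eps\exp(\eps\cos 2\pi px) \ ,
\end{equation}
where $c_\eps>0$ is chosen so that the mean value over $[0,1]$ is $1$. It will be
important that this entire function has no complex zeros.

\begin{definition}
  A {\em twist} with denominator $q\in\N$ is a map of the form
  \begin{equation} \label{e.twist}
    T(x,y) \ = \ (x+\alpha_1,\ y+\alpha_2+\ph(x)) \ , \qquad
    \ph \ = \ \omega\left(\frac1\Pi-1\right) \ ,
  \end{equation}
  where $\Pi=\Pi_{p,\eps_0}$, $p$ divides $q$, $\omega,\eps_0>0$, and
  $\alpha=(\alpha_1,\alpha_2)$ belongs to the lattice
  $\Lambda=\frac1p\Z\times\frac1q\Z$. The invariant measure $\mu=\Pi(x)\,dx\,dy$
  is called the {\em area} of $T$.
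\end{definition}

Since $\int_0^1\ph\Pi\,dx=0$, the mean displacement of $T$ with respect to $\mu$
is $\alpha$, and the entire function
\[
  \Phi(x) \ := \ \int_0^x \ph(t)\Pi(t)\,dt
\]
is $1/p$-periodic.

We fix a twist $T$ for this section and the next. All constants may depend on
$T$. Let $q'$ be a large multiple of $q$, and put
\begin{equation}
  \eta \ := \ 1/q' \ , \qquad \eps \ := \ \eta^{3/4} \ , \qquad
  \tPi \ := \ \Pi_{q,\eps} \ .
\end{equation}
Limits $\eta\to0$ are always taken along these values.

The map $T$ is the composition of $R_\alpha$ with the time-one map of the vector
field $\ph\,\partial_y$. If we add the drift $(\eta/\Pi)\,\partial_x$ to this
field, the orbits become the closed curves on which
\begin{equation}
  J \ := \ y-\Phi(x)/\eta
\end{equation}
is constant. All of them have period $1/\eta$. We are going to change time so
that the period becomes $\tPi(J)/\eta$.

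The function $\Pi$ is even, has mean value $1$ and has negative derivative on
$(0,\frac1{2p})$. Hence the real zeros of $\ph$ are simple and form a set $\pm
c+\frac1p\Z$ with $c\in(0,\frac1{2p})$. The function
\[
  k(x) \ := \ 1-\cos 2\pi p(x+c)
\]
is positive on $C:=c+\frac1p\Z$ and vanishes at the other zeros of $\ph$. Let
\[
  I(\lambda) \ := \ \int_0^1 k(x)\,e^{2\pi i\lambda\Phi(x)}\,\Pi(x)\,dx \ .
\]
Away from $C$ the quotient $k/\Phi'$ is smooth, so integration by parts shows
that this region contributes $O(|\lambda|^{-1})$. The points of $C$ are
non-degenerate critical points of $\Phi$, and by periodicity they all give the
same contribution. The stationary phase formula \cite[Chapter VIII]{St} therefore
yields $|I(\lambda)|=c_0|\lambda|^{-1/2}+O(|\lambda|^{-1})$ with $c_0>0$. In
particular,
\begin{equation} \label{e.I}
  |I(\lambda)| \ \geq \ \tfrac12 c_0|\lambda|^{-1/2} \qquad
  \textrm{for all large } |\lambda| \ .
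\end{equation}

Next, write $\tPi(J)=1+\sum_{m\neq0}a_me^{2\pi imqJ}$. Multiplying the power
series of $\exp(\eps e^{it}/2)$ and $\exp(\eps e^{-it}/2)$ gives
$a_m=c_\eps\sum_{j\geq0}\frac{(\eps/2)^{2j+|m|}}{j!\,(j+|m|)!}$, and the same
expression with $m=0$ equals $1$. Consequently
\begin{equation} \label{e.am}
  0 \ < \ a_m \ = \ a_{-m} \ \leq \ \frac{(\eps/2)^{|m|}}{|m|!} \ .
\end{equation}
For small $\eta$, define
\begin{equation} \label{e.kappa}
  \kappa(x,y) \ := \ k(x)\sum_{m\neq0}\frac{a_m}{I(mq/\eta)}\,e^{2\pi imqy} \ .
\end{equation}
Let $\Psi^t_\eta$ be the flow of the vector field
\begin{equation} \label{e.W}
  W_\eta \ := \ \frac1{1+\kappa}
  \left(\frac{\eta}{\Pi}\,\partial_x+\ph\,\partial_y\right) \ ,
\end{equation}
and put $T_\eta:=R_\alpha\circ\Psi^1_\eta$ and $\mu_\eta:=(1+\kappa)\mu$. Part (a)
of the following statement shows that these definitions make sense.

\begin{prop} \label{p.step}
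  The following holds for all sufficiently small $\eta$.
  \alphlist
  \item The function $\kappa$ is entire, $\Lambda$-periodic and real on $\R^2$.
    As $\eta\to0$, it tends to zero uniformly on compact subsets of $\C^2/\Z^2$.
  \item The flow $\Psi^t_\eta$ commutes with $R_\alpha$ and preserves the
    probability measure $\mu_\eta$. The map $g_\eta:=T^{-1}\circ T_\eta$ extends
    holomorphically to any given strip once $\eta$ is small enough, and
    converges uniformly to the identity there.
  \item There is an entire map $G_\eta:\C^2\to\C^2$, with first component $J$ and
    with Jacobian determinant $-(1+\kappa)\Pi(x)/\tPi(J)$, which induces an
    analytic diffeomorphism of $\T^2$ homotopic to $\iota$. It conjugates
    $T_\eta$ to the twist
    \begin{equation} \label{e.newtwist}
      \tT(x,y) \ = \ \left(x+\alpha_2,\ y+(\alpha_1+\eta)+
      \eta\left(\frac1{\tPi(x)}-1\right)\right)
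    \end{equation}
    with denominator $q'$, and it sends $\mu_\eta$ to the area of $\tT$.
  \listend
\end{prop}

\proof (a) By (\ref{e.I}) and (\ref{e.am}), the $m$-th coefficient in
(\ref{e.kappa}) is bounded by a constant times
$|m|^{1/2}\eta^{-1/2}\eps^{|m|}/|m|!$. Hence $\kappa$ is entire, and it is
$O(\eps\eta^{-1/2})=O(\eta^{1/4})$ on each compact set. It is real on $\R^2$
because $I(-\lambda)=\overline{I(\lambda)}$. Periodicity is clear.

(b) The field $W_\eta$ is $\Lambda$-periodic, and $(1+\kappa)\Pi\,
W_\eta=\eta\,\partial_x+\ph\Pi\,\partial_y$ is divergence-free. The total mass of
$\mu_\eta$ is $1$, since $\kappa$ has mean zero on vertical circles. By (a),
$W_\eta$ converges to $W_0=\ph\,\partial_y$ uniformly on compact subsets of
$\C^2/\Z^2$. The flow $\Psi_0^t(x,y)=(x,y+t\ph(x))$ of $W_0$ is defined on all of
$\C^2/\Z^2$. As $g_\eta=\Psi_0^{-1}\circ\Psi_\eta^1$, the last assertion follows
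from the continuous dependence of solutions on the vector field.

(c) We use $(x,J)$ as coordinates, and we note that $W_\eta J=0$. Consider the
entire function
\[
  \theta(x,J) \ := \ \int_0^x
  \bigl(1+\kappa(t,J+\Phi(t)/\eta)\bigr)\,\Pi(t)\,dt \ .
\]
It satisfies $W_\eta\theta=\eta$ and is $1/q$-periodic in $J$. The coefficients
in (\ref{e.kappa}) were chosen so that $\theta(1,J)=\tPi(J)$. Since the integrand
is $1/p$-periodic in $t$, we get $\theta(x+1/p,J)=\theta(x,J)+\tPi(J)/p$. Let
\[
  G_\eta \ := \ (J,\xi) \ , \qquad \xi \ := \ \theta(x,J)/\tPi(J) \ .
\]
This map is entire, because $\tPi$ has no zeros, and
$G_\eta(z+v)=G_\eta(z)+\iota(v)$ for all $v\in\Lambda$. We have
$\partial_x\xi=(1+\kappa)\Pi/\tPi$ at constant $J$. This gives the formula for
the Jacobian and the statement about the measures. As $\partial_x\xi>0$ on $\R^2$,
it also shows that $G_\eta$ induces a diffeomorphism of $\T^2$. Finally,
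$G_\eta$ transforms $\Psi^1_\eta$ into $(J,\xi)\mapsto(J,\xi+\eta/\tPi(J))$ and
$R_\alpha$ into $R_{\iota(\alpha)}$. Their composition is (\ref{e.newtwist}). It
is a twist, as $q$ divides $q'$ and
$(\alpha_2,\alpha_1+\eta)\in\frac1q\Z\times\frac1{q'}\Z$. \qed

\section{Deviations and decay of correlations}
\label{Deviations}

We now study the real dynamics of $T_\eta$. The point of the next statement is
that there is no relation between the time $n$ and the parameter $\eta$.

\begin{prop} \label{p.mixing}
  Suppose $u$ and $v$ are continuous functions on $\T^2$, and $v$ has mean zero
  on every vertical circle. Then for every $\gamma>0$ there exist $n_0\in\N$ and
  $\eta_0>0$ such that
  \[
    \left|\int u\cdot(v\circ T_\eta^n)\,d\mu_\eta\right| \ < \ \gamma
    \qquad \textrm{for all } n\geq n_0 \textrm{ and } \eta<\eta_0 \ .
  \]
\end{prop}

This says nothing about functions of $x$ alone. These will be dealt with by the
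following statement, applied one step earlier in the construction.

\begin{prop} \label{p.equi}
  Suppose $u$ is a continuous function on $\T^2$, and let $\eta\to0$.
  \alphlist
  \item The mean of $u\circ G_\eta^{-1}$ over a vertical circle converges to
    $\int u\,d\mu$, uniformly over all vertical circles.
  \item The integral $\int u\,d\nu$ converges to $\int u\,d\mu$, uniformly over
    all $T_\eta$-invariant measures $\nu$.
  \listend
\end{prop}

For the proofs it is convenient to take $\int_0^x\Pi$ as the first coordinate,
which we call $x$ again {\em throughout this section}. This change is analytic
and commutes with the translations by $\Lambda$. It turns $\mu$ into Lebesgue
measure, and we now have
\[
  W_\eta \ = \ \frac{\eta\,\partial_x+\ph\,\partial_y}{1+\kappa} \ , \qquad
  \Phi' \ = \ \ph \ , \qquad
  I(\lambda) \ = \ \int_0^1 k\,e^{2\pi i\lambda\Phi}\,dx \ .
\]
The functions $\ph,\Phi,k$ remain real-analytic and $1/p$-periodic, and
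(\ref{e.kappa}) is unchanged. The function $\ph$ still has two simple zeros per
period, one of them in the coset $C$ of $\frac1p\Z$ and the other a zero of $k$.
Since $\ph'$ has opposite signs at these two zeros, $1/p$ is the least period of
$\ph$.

Two lemmas are needed. The first is a standard fact about oscillatory integrals.

\begin{lem} \label{l.oscillatory}
  Suppose the functions $\vartheta_j:\T^1\to\R$ converge in ${\cal C}^2$ to a
  non-constant real-analytic function $\vartheta$, that $b_j\to b$ in
  $L^1(\T^1)$, and that $|\lambda_j|\to\infty$. Then $\int b_je^{2\pi
  i\lambda_j\vartheta_j}\,dx\to0$.
\end{lem}

\proof Up to an arbitrarily small error in $L^1$, we can replace $b_j$ for all
large $j$ by a fixed smooth function $\tilde b$ that vanishes near the finitely
many critical points of $\vartheta$. Integration by parts then bounds the
integral by $|\lambda_j|^{-1}\|(\tilde b/\vartheta_j')'\|_{L^1}$, which tends to
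zero. \qed
\medskip

The second lemma describes the horizontal motion. The time which the orbit with
first integral $J$ takes to go from $x$ to $x'$ is $\Theta(x,x',J)/\eta$, where
\[
  \Theta(x,x',J) \ := \ \int_x^{x'}
  \bigl(1+\kappa(t,J+\Phi(t)/\eta)\bigr)\,dt \ .
\]
It turns out that the time change is felt almost exclusively when the orbit
crosses $C\times\T^1$. For $x,x'\in\R\setminus C$, let $N=N(x,x')$ be the integer
for which $x+N/p$ and $x'$ lie in the same component of $\R\setminus C$. If
$x\leq x'$, this is the number of points of $C$ between $x$ and $x'$.

\begin{lem} \label{l.transit}
  For each $\delta>0$ there is a constant $A_\delta$ with the following property.
  If $\eta$ is small and $x,x'\in\R$ have distance at least $\delta$ from $C$,
  then
  \[
    \Theta(x,x',J) \ = \ x'-x+\frac Np\bigl(\tPi(J)-1\bigr)+Q(x,x',J) \ ,
  \]
  where $|Q|+|\partial_JQ|\leq A_\delta\,\eta^{5/4}$.
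\end{lem}

\proof By periodicity, the integral of $ke^{2\pi i\lambda\Phi}$ from $x$ to
$x+N/p$ is $\frac NpI(\lambda)$. The interval between $x+N/p$ and $x'$ has length
less than $1/p$ and distance at least $\delta$ from $C$. On it, $k/\ph$ is smooth
with bounds that depend only on $\delta$. An integration by parts gives
\[
  \int_x^{x'}k\,e^{2\pi i\lambda\Phi}\,dt \ = \ \frac NpI(\lambda)
  +O(|\lambda|^{-1}) \ ,
\]
with a constant depending on $\delta$. We insert this into (\ref{e.kappa}), with
$\lambda=mq/\eta$. The main terms add up to $\frac Np(\tPi(J)-1)$. The remainder
has the form $Q=\sum_{m\neq0}Q_m(x,x')e^{2\pi imqJ}$, and (\ref{e.I}) gives
$Q_m=O(a_m\eta^{1/2})$. By (\ref{e.am}) we have $\sum|m|a_m=O(\eps)$, and
$\eps\eta^{1/2}=\eta^{5/4}$. \qed

\proof[Proof of Proposition~\ref{p.mixing}] We take arbitrary sequences $\eta\to0$
and $n\to\infty$, omitting the index, and show that the integrals tend to zero
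along a subsequence. We have $T_\eta^n=R_{n\alpha}\circ\Psi_\eta^n$, and we may
assume that $n\alpha$ is constant modulo $\Z^2$. Replacing $v$ by $v\circ
R_{n\alpha}$, we can work with $\Psi^n_\eta$ in place of $T_\eta^n$. By Fej\'er's
theorem in the variable $y$, it suffices to treat
\[
  v(x,y) \ = \ b(x)\,e^{2\pi ily}
\]
with $b$ continuous and $l\in\Z\setminus\{0\}$. We may assume $|u|,|b|\leq1$.
Since $\kappa\to0$ uniformly, we can also replace $\mu_\eta$ by Lebesgue measure
in the integral.

Let $s:=n\eta$. For $z=(x,y)\in\R^2$, the image $(x^*,y^*)=\Psi^n_\eta(z)$ is
determined by
\begin{equation} \label{e.image}
  \Theta(x,x^*,J) \ = \ s \ , \qquad y^* \ = \ J+\Phi(x^*)/\eta \ .
\end{equation}
Fix a small $\delta>0$ and let
\[
  E \ := \ \{x\in\T^1 \mid \dist([x,x+s],C)\geq\delta\} \ .
\]
We split the integral according to whether $x$ belongs to $E$ or not.
\medskip

\noindent{\em Orbits that do not cross $C$.} The set $E$ is empty unless $s\leq
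1/p-2\delta$. We may therefore assume here that $s$ converges to some
$s_0\in[0,1/p-2\delta]$. Let $x\in E$. For $x'$ within $\delta/2$ of $x+s$ we have
$N(x,x')=0$, so that $\Theta(x,x',J)=x'-x+O(\eta^{5/4})$ by
Lemma~\ref{l.transit}. As $\Theta$ is increasing in $x'$, it follows from
(\ref{e.image}) that
\[
  x^* \ = \ x+s+O(\eta^{5/4}) \ , \qquad
  y^* \ = \ y+n\vartheta_s(x)+O(\eta^{1/4}) \ ,
\]
where $\vartheta_s(x):=(\Phi(x+s)-\Phi(x))/s$. Hence the integral of
$u\cdot(v\circ\Psi_\eta^n)$ over $E\times\T^1$ equals
\begin{equation} \label{e.first}
  \int_E\left(b(x+s)\int_0^1u(x,y)\,e^{2\pi ily}\,dy\right)
  e^{2\pi iln\vartheta_s(x)}\,dx \ + \ o(1) \ .
\end{equation}
The functions $\vartheta_s$ converge in ${\cal C}^2$ to $\vartheta_{s_0}$, where
$\vartheta_0:=\ph$. This limit is analytic. It is not constant, because for
$0<s_0<1/p$ its derivative is $(\ph(x+s_0)-\ph(x))/s_0$ and $1/p$ is the least
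period of $\ph$. The set $E$ consists of $p$ intervals with converging endpoints,
so the amplitudes in (\ref{e.first}) converge in $L^1$. As $n\to\infty$,
Lemma~\ref{l.oscillatory} shows that (\ref{e.first}) tends to zero.
\medskip

\noindent{\em Orbits that cross $C$.} Here all estimates will be uniform in
$s\geq0$. Call $z=(x,y)$ {\em good} if both $x$ and $x^*$ have distance at least
$2\delta$ from the zeros of $\ph$, and $|\sin2\pi qJ|\geq\delta$. The flow
preserves $\mu_\eta$, and $(x,y)\mapsto(x,J)$ preserves Lebesgue measure. The
points which are not good therefore have measure at most $A\delta$, where $A$
does not depend on $\delta$, $\eta$ or $n$.

Let $z$ be good with $x\notin E$, and let $N=N(x,x^*)\geq0$. If $N$ were zero, then
$[x,x^*]$ would have distance at least $2\delta$ from $C$, and
Lemma~\ref{l.transit} would give $x^*=x+s+O(\eta^{5/4})$. For small $\eta$ this
contradicts $x\notin E$. Thus $N\geq1$. Furthermore, $\frac12\leq1+\kappa\leq2$
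implies $s/2\leq x^*-x\leq2s$, and we have $|N-p(x^*-x)|<1$. It follows that
\begin{equation} \label{e.N}
  A_0^{-1} \ \leq \ \frac{N}{1+s} \ \leq \ A_0
\end{equation}
for a constant $A_0$ depending only on $p$.

Fix $L>0$. We follow the short vertical segment
\[
  z_\sigma \ := \ (x,y+\sigma\ell) \ , \quad \sigma\in[0,1] \ , \qquad
  \textrm{where } \ \ell \ := \ \frac{L\,\eta^{1/4}}{1+s} \ ,
\]
and write $(x^*_\sigma,y^*_\sigma)=\Psi^n_\eta(z_\sigma)$. The value of the first
integral at $z_\sigma$ is $J+\sigma\ell$. As long as $x^*_\sigma$ has distance at
least $\delta$ from $C$, the number $N$ stays the same. We can then differentiate
(\ref{e.image}) and use Lemma~\ref{l.transit} to obtain
\[
  \bigl(1+\kappa(x_\sigma^*,y_\sigma^*)\bigr)\,\frac{dx^*_\sigma}{d\sigma}
  \ = \ -\ell\left(\frac Np\,\tPi'(J+\sigma\ell)+O(\eta^{5/4})\right) \ .
\]
Now $\tPi'(J)=-2\pi q\eps\sin2\pi qJ+O(\eps^2)$ and $\ell\eps=L\eta/(1+s)$, while
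$\ell$ and $\kappa$ tend to zero. In view of (\ref{e.N}), we arrive at
\begin{equation} \label{e.derivative}
  \frac1\eta\,\frac{dx^*_\sigma}{d\sigma} \ = \
  \frac{2\pi qL}{p}\cdot\frac{N}{1+s}\cdot\sin2\pi qJ \ + \ o(1) \ .
\end{equation}
Here and below, the error terms may depend on $\delta$ and $L$, but they are
uniform in $z$, $\sigma$ and $s$. In particular $x^*_\sigma=x^*+O(\eta)$. So
$x^*_\sigma$ never comes within $\delta$ of $C$, and (\ref{e.derivative}) is valid
on all of $[0,1]$. The second equation in (\ref{e.image}) now yields
\begin{equation} \label{e.stretch}
  y^*_\sigma \ = \ y^*+\sigma\beta(z)+o(1) \ , \qquad
  \beta(z) \ := \ \frac{2\pi qL}{p}\cdot\frac{N}{1+s}\cdot
  \ph(x^*)\sin2\pi qJ \ .
\end{equation}
Since $z$ is good, (\ref{e.N}) implies $|\beta(z)|\geq d_\delta L$, with
$d_\delta>0$ independent of $L$. Thus the image of our segment is almost a long
vertical segment, traversed at constant speed. By the uniform continuity of $u$
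and $b$,
\[
  \left|\int_0^1u(z_\sigma)\,v(\Psi^n_\eta(z_\sigma))\,d\sigma\right| \ \leq \
  \left|\int_0^1e^{2\pi il\beta(z)\sigma}\,d\sigma\right|+o(1) \ \leq \
  \frac1{d_\delta L}+o(1) \ .
\]

The set $(\T^1\setminus E)\times\T^1$ is invariant under vertical translations.
The integral of $u\cdot(v\circ\Psi^n_\eta)$ over it is therefore unchanged if we
replace the integrand at each point $z$ by its mean over the segment $z_\sigma$.
Its absolute value is then at most $A\delta+1/(d_\delta L)+o(1)$.

Together with the first part, this bounds the upper limit of the absolute value
of the whole integral by $A\delta+1/(d_\delta L)$. We let first $L\to\infty$ and
then $\delta\to0$. \qed

\proof[Proof of Proposition~\ref{p.equi}] (a) The mean over the vertical circle
with first coordinate $J$ is
\[
  \frac1{\tPi(J)}\int_0^1\bigl(u\cdot(1+\kappa)\bigr)(x,J+\Phi(x)/\eta)\,dx \ .
\]
Both $\tPi$ and $1+\kappa$ converge uniformly to $1$ on the reals. It is enough
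to consider $u=b(x)e^{2\pi ily}$. The case $l=0$ is clear. For $l\neq0$, the
modulus of the mean is $|\int be^{2\pi il\Phi/\eta}dx|+o(1)$, uniformly in $J$,
and Lemma~\ref{l.oscillatory} applies.

(b) Suppose that $T_\eta$-invariant measures $\nu_\eta$ converge weakly to $\nu$
along some sequence $\eta\to0$. We must show that $\nu$ is Lebesgue measure. The
map $T^q_\eta$ coincides with $\Psi^q_\eta$ on $\T^2$, and it increases the first
coordinate by $q\eta(1+o(1))$, uniformly. For every smooth function $b$ of $x$,
\[
  0 \ = \ \frac1{q\eta}\int(b\circ T^q_\eta-b)\,d\nu_\eta \ \longrightarrow \
  \int b'\,d\nu \ .
\]
So the first marginal of $\nu$ is Lebesgue measure. In addition, $\nu$ is
invariant under $T^q(x,y)=(x,y+q\ph(x))$, and $q\ph(x)$ is irrational for all but
countably many $x$. Almost all conditional measures of $\nu$ on vertical circles
are thus invariant under irrational rotations, and so they are uniform. \qed

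\section{Construction of a mixing pseudo-rotation}
\label{Construction}

It remains to repeat the step of Section~\ref{Twists} infinitely often without
losing analyticity. Fix $r>0$. We call $(h,T)$ {\em admissible} if $T$ is a twist,
$h$ is an analytic diffeomorphism of $\T^2$, both $h$ and $f=h^{-1}\circ T\circ h$
extend to holomorphic maps from a neighbourhood of $S_r$ to $\C^2/\Z^2$, and the
Jacobian determinant of $h$ has no zeros on $S_r$. The extension of $h$ is not
required to be injective. The pull-back of the area of $T$ by $h$ is an
$f$-invariant measure. Its density $w$ is $\pm(\Pi\circ h_1)\det Dh$, where $h_1$
is the first component of $h$, so $w$ is also holomorphic near $S_r$.

\begin{lem} \label{l.admissible}
  Suppose $(h,T)$ is admissible. Then $(G_\eta\circ h,\tT)$ is admissible for all
  small $\eta$. The associated map and density are
  \[
    f_\eta \ = \ h^{-1}\circ T_\eta\circ h \ , \qquad
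    w_\eta \ = \ (1+\kappa\circ h)\,w \ ,
  \]
  and $\|f_\eta-f\|_r+\|w_\eta-w\|_r\to0$ as $\eta\to0$.
\end{lem}

\proof The formulas follow from Proposition~\ref{p.step}(c). The set $h(S_r)$ is
compact, so $\kappa\circ h\to0$ uniformly on $S_r$. This proves the convergence
of $w_\eta$. It also shows that the Jacobian determinant of the holomorphic map
$G_\eta\circ h$ has no zeros on $S_r$ when $\eta$ is small.

Choose $r'>r$ such that $f$ and $h$ are holomorphic near $S_{r'}$ and $Dh$ is
invertible there. By compactness, there are $d,d'>0$ such that for each $z\in
S_{r'}$ the map $h$ is injective on the ball $B_d(z)$, and the image of this ball
contains $B_{d'}(h(z))$. The local inverses have uniformly bounded derivatives if
$d$ is small. By Proposition~\ref{p.step}(b),
\[
  \hat g_\eta(z) \ := \ (h_{|B_d(z)})^{-1}\bigl(g_\eta(h(z))\bigr)
\]
is defined on $S_{r'}$ for small $\eta$ and converges uniformly to the identity.
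Near each point it is a composition of holomorphic maps. On $\T^2$ it agrees with
$h^{-1}\circ g_\eta\circ h$, since the latter also converges to the identity.
Hence $f\circ\hat g_\eta$ is a holomorphic extension of $f_\eta$ to a
neighbourhood of $S_r$, and it converges to $f$ uniformly on $S_r$. \qed

\proof[\bf Proof of Theorem~\ref{t.main}] Let $(u_i)_{i\in\N}$ be dense in the unit
ball of the space of continuous real functions on $\T^2$. For a continuous map
$g:\T^2\to\T^2$ and a continuous function $w$, put
\[
  \mathrm{Cor}_{ij}(g,w,t) \ := \ \int u_i\cdot(u_j\circ g^t)\,w\,dz \ - \
  \int u_iw\,dz\int u_jw\,dz \ .
\]

We construct admissible pairs $(h_n,T_n)$ with denominators $q_n$, together with
increasing integers $t_n$ and numbers $\delta_n>0$. Let $f_n$, $w_n$ and
$\mu_n=w_n\,dz$ be the associated maps, densities and measures. For a continuous
function $u$, let $M_nu(z)$ be the mean of $u\circ h_n^{-1}$ over the vertical
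circle through $h_n(z)$. We require the following for $n\geq1$, with $(iv)_1$
being void.
\begin{list}{$(\roman{enumi})_n$}{\usecounter{enumi}}
\item $\|f_n-f_{n-1}\|_r+\|w_n-w_{n-1}\|_r\leq\delta_{n-1}$.
\item $|M_nu_i-\int u_i\,d\mu_n|<1/n$ on $\T^2$ for all $i\leq n$.
\item $|\int u_i\,d\nu-\int u_iw_n\,dz|<1/n$ for all $i\leq n$ and all
  $f_n$-invariant measures $\nu$.
\item $|\mathrm{Cor}_{ij}(f_n,w_n,t)|<2/(n-1)$ for all $i,j\leq n-1$ and all
  $t\geq t_{n-1}$.
\listend

To begin with, let $h_0=\Id$ and let $T_0$ be a twist whose vector is a rational
approximation of the given vector $\alpha$. If $\omega$ and $\eps_0$ are small,
then $\|f_0-R_\alpha\|_r$ and $\|w_0-1\|_r$ are as small as we like. Let $t_0=1$,
and let $\delta_0$ be small.

Suppose $(h_n,T_n)$ has been constructed. We apply Lemma~\ref{l.admissible} to this
pair, and we write $f_\eta$ and $w_\eta$ for the resulting map and density. If
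$n\geq1$, three choices are made in turn; for $n=0$ only the third is needed.

First we choose $t_n$. For $j\leq n$, decompose
\[
  u_j \ = \ (u_j-M_nu_j)+\left(M_nu_j-\int u_j\,d\mu_n\right)+\int u_j\,d\mu_n \ .
\]
In the coordinates given by $h_n$, the first term has mean zero on vertical
circles, so that Proposition~\ref{p.mixing} applies to it. The second term is
less than $1/n$ in absolute value by $(ii)_n$. The third is a constant, which
differs from $\int u_jw_\eta\,dz$ by $o(1)$ as $\eta\to0$. Hence there are
$t_n>t_{n-1}$ and $\eta_0>0$ such that
\begin{equation} \label{e.cor}
  |\mathrm{Cor}_{ij}(f_\eta,w_\eta,t)| \ < \ 2/n \qquad
  \textrm{for all } i,j\leq n,\ t\geq t_n,\ \eta<\eta_0 \ .
\end{equation}

Secondly, we choose $\delta_n\leq\delta_{n-1}/2$ so small that $(iii)_n$, and also
$(iv)_n$ for the finitely many times $t_{n-1}\leq t\leq t_n$, remain true when
$(f_n,w_n)$ is replaced by any continuous pair $(g,w)$ at uniform distance at
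most $2\delta_n$ on $\T^2$. For $(iii)_n$ this is possible because weak limits of
invariant measures of maps converging to $f_n$ are $f_n$-invariant.

Thirdly, we choose $\eta=1/q_{n+1}$ and put $(h_{n+1},T_{n+1}):=(G_\eta\circ
h_n,\tT)$. If the multiple $q_{n+1}$ of $q_n$ is large enough, then $(i)_{n+1}$
holds by Lemma~\ref{l.admissible}, $(ii)_{n+1}$ and $(iii)_{n+1}$ hold by
Proposition~\ref{p.equi}, and $(iv)_{n+1}$ holds by (\ref{e.cor}). We also ask
that
\begin{equation} \label{e.growth}
  q_{n+1} \ \geq \ (n+2)\,q_n \qquad \textrm{and} \qquad
  2q_n/q_{n+1} \ < \ \psi(q_n) \ .
\end{equation}
This completes the induction.
\medskip

By $(i)$, the limits $f=\lim f_n$ and $w=\lim w_n$ exist uniformly on $S_r$ and
are holomorphic in its interior. They are close to $R_\alpha$ and to $1$,
respectively. By the Cauchy estimates, $f$ is an analytic diffeomorphism of
$\T^2$, and it preserves the probability measure $\mu_\infty=w\,dz$, whose density
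is positive. The distance from $(f,w)$ to $(f_n,w_n)$ is at most $\sum_{m\geq
n}\delta_m\leq2\delta_n$. The choice of $\delta_n$ therefore has two consequences.

On the one hand, every $f$-invariant measure $\nu$ satisfies $|\int
u_i\,d\nu-\int u_i\,d\mu_\infty|<1/n$ for all $n\geq i$, so that $\nu=\mu_\infty$.
Thus $f$ is uniquely ergodic. It is minimal, because every non-empty closed
invariant set carries an invariant measure and $\mu_\infty$ has full support.

On the other hand, $|\mathrm{Cor}_{ij}(f,w,t)|<2/(n-1)$ whenever $i,j\leq n-1$
and $t_{n-1}\leq t\leq t_n$. So $\mathrm{Cor}_{ij}(f,w,t)\to0$ as $t\to\infty$
for all $i$ and $j$. As the $u_i$ span a dense subspace of $L^2(\mu_\infty)$, the
map $f$ is mixing.

We turn to the rotation vector. Let $F_n$ and $F$ be the lifts given by the
construction, and let $\rho_n=\int(F_n-\Id)\,d\mu_n$. The map $h_n$ is homotopic
to $\iota^n$, so $\iota^n(\rho_n)$ is the mean displacement of $T_n$. By
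(\ref{e.newtwist}),
\[
  \rho_n \ \in \ \tfrac1{q_n}\Z^2 \ , \qquad
  \rho_{n+1} \ = \ \rho_n+\tfrac1{q_{n+1}}\,\iota^n(1,0) \ .
\]
These vectors converge to $\rho=\int(F-\Id)\,d\mu_\infty$. By unique ergodicity,
$(F^t-\Id)/t$ converges uniformly to $\rho$, so the rotation set is $\{\rho\}$.
From (\ref{e.growth}) we get $\|\rho-\rho_n\|\leq2/q_{n+1}$, and hence
$\dist(q_n\rho,\Z^2)<\psi(q_n)$. Suppose that $\langle v,\rho\rangle\in\Z$ for some
$v\in\Z^2$. Then $\langle v,\rho-\rho_n\rangle$ belongs to $\frac1{q_n}\Z$ and is
$o(1/q_n)$, so it vanishes for all large $n$. Thus $v$ is orthogonal to both
coordinate vectors, and $v=0$. This shows that $f$ is an irrational
pseudo-rotation.

Finally, we transform $\mu_\infty$ into Lebesgue measure. Let $\bar
w(x)=\int_0^1w(x,y)\,dy$ and
\[
  K(x,y) \ := \ \left(\int_0^x\bar w(t)\,dt\ ,\ \
  \frac1{\bar w(x)}\int_0^yw(x,t)\,dt\right) \ .
\]
This map commutes with the integer translations and has Jacobian determinant
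$w$. So it induces an analytic diffeomorphism of $\T^2$, homotopic to the
identity, which sends $\mu_\infty$ to Lebesgue measure. The conjugate $K\circ
f\circ K^{-1}$ is area-preserving, minimal, uniquely ergodic and mixing, and it
satisfies (b). Moreover, $K-\Id$ is as small as we like on the interior of $S_r$
if $w-1$ is small enough. In that case $K$ has a holomorphic inverse close to the
identity on $S_{r-1}$. Carrying out the construction with $r+2$ in place of $r$,
and with sufficiently small initial errors, we obtain (a). \qed

\begin{bem}
  Our examples lie in the ${\cal C}^\infty$-closure of the set of smooth
  conjugates of rotations, which is the natural setting of the method of Anosov
  and Katok. Indeed, if $\kappa$ is replaced by $0$ in (\ref{e.W}), then $T_\eta$
  still converges to $T$, and it is a rotation in the coordinates
  $(\int_0^x\Pi,J)$. So every $f_n$ belongs to this closure. The examples also
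  have zero topological entropy, since a smooth surface diffeomorphism with
  positive entropy has periodic points \cite{Ka}.
\end{bem}

The proof gives no rate of mixing, and it does not address correlations of more
than two functions. It also depends on the freedom to take $q_{n+1}$ very large.
We therefore end with two problems that it leaves unanswered.

\begin{question}
  \alphlist
  \item Can the diffeomorphism in Theorem~\ref{t.main} be chosen mixing of all
    orders?
  \item Is there an analytic area-preserving mixing pseudo-rotation of $\T^2$
    whose rotation vector is Diophantine?
  \listend
\end{question}

\end{document}
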